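\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,times}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\AND}{AND}
\DeclareMathOperator{\OR}{OR}

\title{An Isoperimetric Strengthening of Friedgut's DNF Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Friedgut's DNF conjecture is now known in a sharp form: for $p\leq 1/2$, a Boolean function of total influence $K\geq1$ on the $p$-biased cube is $\eps$-close to a positive decision list of width $2^{O(K/\eps)}$, and to a monotone DNF of that width if it is monotone.

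We show that only the influence in excess of the isoperimetric minimum has to enter the exponent. If $f$ has measure $\mu$ and normalized total influence at most $\mu(\log_p\mu+M)$, where $M\geq\eps\log_2(1/\eps)$, then $f$ is $\eps\mu$-close to a positive decision list of width $\log_p\mu+2^{O(M/\eps)}$. For monotone $f$ we get a monotone DNF of this width with $(1/p)^{2^{O(M/\eps)}}$ terms. The width is optimal for every $p\leq1/2$. The result implies the sharp form of Friedgut's conjecture, and it extends to all these biases a theorem that Keller and Lifshitz proved for the uniform measure.
\end{abstract}

\section{Introduction}
\subsection{Background}
Throughout, $0<p\leq 1/2$, the cube $\{0,1\}^n$ carries the $p$-biased measure $\mu_p$, and its points are identified with subsets of $[n]$. The \emph{boundary} of $f\colon\{0,1\}^n\to\{0,1\}$ is
\[
B[f]=p\sum_{i=1}^n\Pr_{x\sim\mu_p}[f(x)\neq f(x\oplus e_i)].
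\]
The total influence, defined by resampling coordinates, is $I[f]=2(1-p)B[f]$, so the two agree up to a factor of $2$.

For $p=1/2$, a function of bounded total influence is close to a junta~\cite{FriedgutJunta}. For small $p$ this is false, and Friedgut~\cite{Friedgut} conjectured that a monotone function of bounded total influence is instead close to a monotone DNF of bounded width. Building on Hatami's structure theorem~\cite{Hatami}, Liu and Meng~\cite{LM} proved the conjecture with width $2^{O(K^2/\eps^2)}$ for influence $K\geq1$ and error $\eps$. The best known result appears in a note communicated by Filmus and Minzer~\cite{FM}, and it also covers non-monotone functions. A \emph{positive decision list} of width $w$ is a list of rules $(S,b)$, where $|S|\leq w$ and $b\in\{0,1\}$, together with a default bit. On input $x$ it outputs the bit of the first rule with $S\subseteq x$, or the default if there is none. Monotone DNFs are a special case.

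\begin{thm}[\cite{FM}]\label{thm:FM}
Let $K\geq1$ and $\delta>0$. If $I[f]\leq K$, then $f$ is $\delta$-close to a positive decision list of width $2^{O(K/\delta)}$. If $f$ is monotone, the list may be taken to be a monotone DNF.
\end{thm}

The exponent here is optimal for balanced functions. For a function of small measure $\mu=\mu_p(f)$, the meaningful error is $\eps\mu$, and the picture is different. The edge-isoperimetric inequality (see~\cite{KK,EKL}) states that $B[f]\geq\mu\log_p\mu$, with equality for ANDs. Thus part of the influence is forced by the measure alone, and Theorem~\ref{thm:FM} pays exponentially for this part as well. Following Keevash and Long~\cite{KeevashLong}, we call the remainder the \emph{excess}:
\[
\Exc[f]=\frac{B[f]}{\mu}-\log_p\mu\qquad(f\not\equiv0).
\]

Kahn and Kalai~\cite{KK} asked for the structure of functions that are nearly tight for the isoperimetric inequality. Three kinds of answers are known.
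\begin{itemize}
\item If the excess is at most a small multiple of $1/\ln(1/p)$, then $f$ is close to one subcube. This is due to Ellis~\cite{Ellis} for $p=1/2$, and to Ellis, Keller and Lifshitz~\cite{EKL} in general.
\item If $p=1/2$ and the excess is at most $M$, then $f$ is $\eps\mu$-close to a DNF of width $\log_2(1/\mu)+2^{O(M/\eps)}$ with $2^{2^{O(M/\eps)}}$ terms. This is due to Keller and Lifshitz~\cite{KellerLifshitz}. Keevash and Long~\cite{KeevashLong} independently proved a version with $(M/\eps)^2$ in place of $M/\eps$.
\item For every $p$, Keevash, Lifshitz, Long and Minzer~\cite{KLLM} showed that a monotone $f$ with $B[f]<K\mu$, $K\geq1$, has density $e^{-O(K)}$ after some $O(K)$ coordinates are set to $1$. This gives a density boost, but not an approximation.
\end{itemize}
Both proofs for $p=1/2$ find an influential coordinate and recurse, and this is impossible when $p$ is small. For example, fix $j$, let $p\to0$, and take the AND of $j$ disjoint ORs on $p^{-1/j}$ variables each. Its excess is at most $1$, yet each coordinate carries a vanishing share of the boundary.

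\subsection{Main Result}
We prove that the excess controls the width for every bias. All implicit constants in this note are absolute.

\begin{thm}\label{thm:main}
Let $0<\eps\leq1/2$ and $M\geq\eps\log_2(1/\eps)$. Suppose $f\colon\{0,1\}^n\to\{0,1\}$ has measure $\mu>0$ and $B[f]\leq\mu(\log_p\mu+M)$. Then there is a positive decision list $D$ of width at most
\[
\log_p\mu+2^{O(M/\eps)}
\]
such that $\Pr_{x\sim\mu_p}[f(x)\neq D(x)]\leq\eps\mu$.
\end{thm}

\begin{thm}\label{thm:mono}
If the function $f$ in Theorem~\ref{thm:main} is monotone, then $D$ can be taken to be a monotone DNF of width at most $\log_p\mu+2^{O(M/\eps)}$ with at most $(1/p)^{2^{O(M/\eps)}}$ terms.
\end{thm}

Every $M\geq1$ is allowed. If the excess is below $\eps\log_2(1/\eps)$, the theorems give width $\log_p\mu+\eps^{-O(1)}$. In Section~\ref{sec:tight} we show that the width is optimal, up to the constant in the exponent, for every $p$ and at every scale of $\mu$, provided that $\eps\leq1/16$ and $M$ is at least a large multiple of $\eps\log_2(1/\eps)$.

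Theorem~\ref{thm:FM} is a special case. Indeed, if $\mu\leq\delta$ then $f$ is $\delta$-close to $0$. Otherwise take $M=K/\mu$ and $\eps=\delta/(2\mu)$, so that $M/\eps=2K/\delta$ and $\log_p\mu\leq\log_2(1/\delta)$. For sparse functions the new bound is much stronger. Suppose that $M$ and $\eps$ are constants. Then Theorem~\ref{thm:FM} as stated gives width $2^{O(1/\mu)}$, and keeping track of $\mu$ in its proof gives $2^{O(1+\log_p\mu)}$. Theorem~\ref{thm:main} gives $\log_p\mu+O(1)$.

\subsubsection{Juntas of Subcubes}
Both theorems come from a description of $f$ in terms of a few subcubes. For disjoint $P,N\subseteq[n]$, the subcube $C(P,N)$ consists of all $x$ that contain $P$ and avoid $N$. It is \emph{positive} if $N=\emptyset$. A Boolean function $g$ is \emph{determined} by a family $\cC$ of subcubes if $g(x)$ depends only on which members of $\cC$ contain $x$, and $g(x)=0$ when none does.

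\begin{thm}\label{thm:cubes}
Suppose $f$ has measure $\mu>0$ and $\Exc[f]\leq M$. For every integer $d\geq1$ there are a family $\cC$ of subcubes and a function $g$ determined by $\cC$ such that:
\begin{enumerate}
\item $\Pr[f\neq g]\leq O(M\mu/d)$.
\item $\sum_{C\in\cC}\mu_p(C)\leq2^{O(d)}\mu$, and $\mu_p(C)\geq p^{2d}\mu$ for all $C\in\cC$. In particular, $|\cC|\leq p^{-O(d)}$.
\item If $f$ is monotone or $p\leq1/4$, then all members of $\cC$ are positive.
\end{enumerate}
\end{thm}

This also sharpens the density boost of~\cite{KLLM}, in which the parameter $K$ is $\log_p\mu+M$.

\begin{corollary}\label{cor:boost}
Let $M\geq1$, and let $f$ be monotone with measure $\mu>0$ and $\Exc[f]\leq M$. Then there is a set $A$ of size at most $\log_p\mu+O(M)$ such that $\Pr[f(x)=1\mid A\subseteq x]\geq2^{-O(M)}$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:cubes} with $d=O(M)$ so large that the error is at most $\mu/2$. The members of $\cC$ then cover half of the measure of $f^{-1}(1)$, and their measures sum to at most $2^{O(M)}\mu$. Hence $f$ has density at least $2^{-O(M)}$ in one of them. That subcube is positive and has measure at least $p^{2d}\mu$.
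\end{proof}

\subsection{Proof Overview}
Write $F=f^{-1}(1)$ and $k=\log_p\mu$. A random point of $F$ has boundary degree about $k$. We want to place almost all of this boundary in the fixed coordinates of subcubes, where it costs width linearly and not exponentially.

\subsubsection{The Main Argument}
\begin{enumerate}
\item \textbf{Distributing the excess:} the chain rule for relative entropy writes the excess as a sum of non-negative terms, one per coordinate. It follows that $[n]$ splits into two halves, each of which predicts where the pivotal coordinates of the other are likely to be.
\item \textbf{Cutting $F$ into pieces:} given $(u,v)\in F$, we replace each half by a random substitute compatible with the other half. The substitutes name a subcube containing $(u,v)$. They are drawn from a shared random list, so they rarely change when a free coordinate is flipped. This partitions $F$ into pieces. On average, a piece lies in a subcube of codimension $k+O(M)$ (with zeros suitably discounted), and has relative boundary $O(M)$ inside it.
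\item \textbf{Approximating the pieces:} each piece is approximated inside its subcube, with an error proportional to its boundary there. Summing the errors proves Theorem~\ref{thm:cubes}.
\item \textbf{Building the list:} a typical input lies in few of the resulting subcubes, and these share all but a few of their fixed coordinates. So a short subset of the input decides the value of the approximator.
\end{enumerate}
For monotone $f$ one more ingredient is needed. Monotonization adds a random set $y$ to the input $x$, and this can multiply the expected number of relevant subcubes by a factor exponential in $k$. We avoid the loss by showing that $x\cup y$ determines the piece of $x$ up to $O(M)$ bits.

\subsubsection{Comparison of Proof to Prior Works}
The first step refines the entropy proof of the isoperimetric inequality (see~\cite{BLM}). For monotone $f$, the quantity $\Exc[f]\ln(1/p)$ is Han's dual total correlation~\cite{Han} of $\mu_p(\cdot\mid F)$. Austin~\cite{Austin} showed that measures with small dual total correlation are mixtures of near-product measures, and Keevash and Long~\cite{KeevashLong} used entropy and random partitions of the coordinates to study the excess at $p=1/2$. The shared list in the second step is the standard device of correlated sampling~\cite{Broder,Holenstein}.

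The third step is the Fourier argument of~\cite{FM}. We repeat it because we need bounds that scale with the measure of the piece. The fourth step follows the idea in~\cite{FM} of ordering rules by the number of satisfied ANDs. The monotonization operator is that of~\cite{LM}, and the tightness example adapts those of~\cite{KellerLifshitz,FM}. The main new ingredients are the partition in Lemma~\ref{lem:partition} and the estimate in Claim~\ref{claim:entropy}.

\paragraph{Statement of AI use:} the proofs and the text of this note were produced by an AI model.

\section{Preliminaries}
\subsection{Boundaries and Entropy}
We identify sets with their indicators. Put $\omega(1)=1$ and $\omega(0)=p/(1-p)$. For a non-empty $G\subseteq\{0,1\}^n$, charging each boundary edge to its endpoint in $G$ gives
\begin{equation}\label{eq:r}
r(G):=\frac{B[G]}{\mu_p(G)}=\E_{x\sim\mu_p(\cdot\mid G)}\Big[\sum_{i\,:\,x\oplus e_i\notin G}\omega(x_i)\Big].
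\end{equation}
If $G$ lies in a subcube $C=C(P,N)$, let $b(G,C)$ be the part of this sum that comes from the free coordinates $i\notin P\cup N$. Every fixed coordinate leads out of $G$, so
\begin{equation}\label{eq:rbc}
r(G)=b(G,C)+c(C),\qquad\text{where } c(C)=|P|+\tfrac{p}{1-p}|N|.
\end{equation}

We write $\KL(\cdot\|\cdot)$ for relative entropy in nats, and $\KL(q\|p)$ for that of two bits with means $q$ and $p$. The latter is convex in $q$ and at most $(q-p)^2/(p(1-p))$. We set $L=\ln(1/p)$ and note that
\begin{equation}\label{eq:elem}
\frac1L\ln\frac1{1-p}\leq\frac p{1-p}.
\end{equation}
Indeed, $(1-p)\ln(1-p)-p\ln p$ is concave on $[0,1/2]$ and vanishes at both ends.

\begin{fact}\label{fact:han}
Let $0<\lambda<1$, let $G$ be a non-empty subset of a cube, and let $x\sim\mu_\lambda(\cdot\mid G)$. Let $s_+$ and $s_-$ count the coordinates with $x\oplus e_i\notin G$ and with $x_i=1$ or $x_i=0$, respectively. Then
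\[
\ln\frac1{\mu_\lambda(G)}\leq\E[s_+]\ln\frac1\lambda+\E[s_-]\ln\frac1{1-\lambda}.
\]
In particular, $r(G)\geq\log_p\mu_p(G)$.
\end{fact}
\begin{proof}
By the chain rule, the left side equals $\sum_i\E\KL(\Pr[x_i=1\mid x_{<i}]\,\|\,\lambda)$. By convexity, conditioning on $x_{-i}$ instead can only increase each term. The conditional probability is then $\lambda$ if $x\oplus e_i\in G$, and $x_i$ otherwise. This gives the inequality. For the last statement take $\lambda=p$ and use~\eqref{eq:r} and~\eqref{eq:elem}.
\end{proof}

\subsection{Fourier Analysis and Global Hypercontractivity}
Let $\sigma=\sqrt{p(1-p)}$, and let $\chi_S=\prod_{i\in S}(x_i-p)/\sigma$ be the orthonormal Fourier basis. Let $\partial_i\phi=\phi|_{x_i=1}-\phi|_{x_i=0}$, and let $\partial_T$ be the composition of $\partial_i$ over $i\in T$. We use the standard formula (see~\cite{ODonnell})
\[
\partial_T\phi=\sigma^{-|T|}\sum_{S\supseteq T}\widehat\phi(S)\chi_{S\setminus T}.
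\]
For Boolean $\phi$ it gives
\begin{equation}\label{eq:degree}
\sum_S|S|\widehat\phi(S)^2=\sigma^2\sum_i\Pr[\partial_i\phi\neq0]\leq B[\phi].
\end{equation}
The only result that we use without proof is the following.

\begin{lemma}[{\cite[Lemma 3.6]{KLLM}}]\label{lem:GH}
If $\xi\colon\{0,1\}^n\to\mathbb R$ has degree at most $d$ and $\|\partial_T\xi\|_2^2\leq\eta$ for every $T\subseteq[n]$, then $\|\xi\|_4\leq5^d\eta^{1/4}\|\xi\|_2^{1/2}$.
\end{lemma}

\section{Proof of Theorem~\ref{thm:main}}
Fix $f$ of measure $\mu>0$ with $\Exc[f]\leq M$. Write $F=f^{-1}(1)$, $k=\log_p\mu$ and $\nu=\mu_p(\cdot\mid F)$. The first three steps prove Theorem~\ref{thm:cubes} and need no lower bound on $M$.

\subsection{The First Step: Distributing the Excess}
Let $x\sim\nu$. Coordinate $i$ has \emph{type} $0$ at $x$ if $x\oplus e_i\in F$. Otherwise it has type $+$ if $x_i=1$ and type $-$ if $x_i=0$. The type is a function of $x_{-i}$. Given $x_{-i}$, the bit $x_i$ is $1$ for type $+$, is $0$ for type $-$, and is $p$-biased for type $0$.

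For a distribution $\pi=(\pi_+,\pi_-,\pi_0)$ on types, define
\[
q(\pi)=\pi_++p\pi_0,\qquad \beta(\pi)=\pi_++\frac p{1-p}\pi_-,\qquad \Delta(\pi)=\beta(\pi)-\frac{\KL(q(\pi)\|p)}L.
\]
The function $\Delta$ is concave. It vanishes at the point masses on $+$ and $0$, and by~\eqref{eq:elem} it is non-negative at the point mass on $-$. Hence $\Delta\geq0$. Call $\pi$ \emph{heavy} if $\beta(\pi)>p/2$, and \emph{light} otherwise.

\begin{claim}\label{claim:onedim}
If $\pi$ is light then $\beta(\pi)\leq2\Delta(\pi)$. If $\pi$ is heavy then $p\pi_0\leq4\Delta(\pi)$. If $p\leq1/4$ then $\frac p{1-p}\pi_-\leq4\Delta(\pi)$ for every $\pi$.
\end{claim}
\begin{proof}
Write $q=q(\pi)$ and $\beta=\beta(\pi)$. We have $|q-p|=|(1-p)\pi_+-p\pi_-|\leq(1-p)\beta$. Since $1-p\leq L$, this gives $\KL(q\|p)\leq L\beta^2/p$. So $\Delta(\pi)\geq\beta(1-\beta/p)$, which proves the first statement.

If $\pi$ is heavy, let $\rho$ be the distribution with $\rho_\pm=\frac p{2\beta}\pi_\pm$. Then $\beta(\rho)=p/2$, so $\Delta(\rho)\geq p/4$. Also $\pi\geq\pi_0\rho$ entrywise, so $\pi$ is a convex combination in which $\rho$ has weight $\pi_0$. As $\Delta$ is concave and non-negative, $\Delta(\pi)\geq\pi_0\Delta(\rho)\geq p\pi_0/4$.

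In the same way, $\Delta(\pi)\geq\pi_-\big(\frac p{1-p}-\frac1L\ln\frac1{1-p}\big)\geq\frac p{1-p}\pi_-\big(1-\frac1L\big)$. For $p\leq1/4$ we have $1/L<3/4$.
\end{proof}

For $T\subseteq[n]\setminus\{i\}$, let $\pi^i(x_T)$ be the conditional distribution of the type of $i$ given $x_T$, and let $\delta_i(T)=\E\Delta(\pi^i(x_T))$. Then $\Pr[x_i=1\mid x_T]=q(\pi^i(x_T))$. By~\eqref{eq:r}, for any sets $T_i\not\ni i$,
\begin{equation}\label{eq:beta}
\sum_i\E\beta(\pi^i(x_{T_i}))=r(F)\leq k+M.
\end{equation}

\begin{claim}\label{claim:split}
There is a partition $[n]=S_1\cup S_2$ with the following property. If $S(i)$ is the part containing $i$ and $S'(i)$ is the other part, then
\[
\sum_i\delta_i(S(i)\setminus\{i\})\leq2M\qquad\text{and}\qquad\sum_i\delta_i(S'(i))\leq2M.
\]
\end{claim}
\begin{proof}
Order $[n]$ arbitrarily and let $T_i$ be the set of predecessors of $i$. The chain rule gives
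\[
\sum_i\E\KL\big(q(\pi^i(x_{T_i}))\,\|\,p\big)=\KL(\nu\|\mu_p)=kL,
\]
so $\sum_i\delta_i(T_i)\leq M$ by~\eqref{eq:beta}. By Jensen's inequality, $\delta_i(T)$ does not increase when $T$ grows. Listing a given set $S$ first, we conclude that $\sum_{i\in S}\delta_i(S\setminus\{i\})\leq M$. So the first bound holds for every partition.

For a uniformly random partition, both $S(i)\setminus\{i\}$ and $S'(i)$ are uniformly random subsets of $[n]\setminus\{i\}$. The two sums therefore have the same expectation, and some partition satisfies the second bound.
\end{proof}

\subsection{The Second Step: Cutting into Pieces}
\begin{lemma}\label{lem:partition}
There are a partition of $F$ into non-empty pieces $F_\ell$ and subcubes $C_\ell\supseteq F_\ell$ with the following property. Put $r_\ell=r(F_\ell)$ and $b_\ell=b(F_\ell,C_\ell)$, and let $\ell(x)$ be the index of the piece containing $x$. Then
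\[
\E_{x\sim\nu}\big[b_{\ell(x)}+(r_{\ell(x)}-k)\big]\leq105M.
\]
If $f$ is monotone or $p\leq1/4$, all the $C_\ell$ can be taken to be positive.
\end{lemma}

Both summands are non-negative, since $r_\ell\geq\log_p\mu_p(F_\ell)\geq k$ by Fact~\ref{fact:han}. The rest of this subsection proves the lemma.

Take the partition from Claim~\ref{claim:split}, and write $x=(u,v)$ with $u=x_{S_1}$ and $v=x_{S_2}$. Define the sections $V(u)=\{v:(u,v)\in F\}$ and $U(v)=\{u:(u,v)\in F\}$. Independently of $x$, sample an infinite list $(u^1,v^1),(u^2,v^2),\ldots$ of independent $p$-biased points. Let $\hat v(u)$ be the first $v^j$ that lies in $V(u)$, and let $\hat u(v)$ be the first $u^j$ that lies in $U(v)$. Almost surely these exist for all non-empty sections. The point $\hat v(u)$ has distribution $\mu_p(\cdot\mid V(u))$, and similarly for $\hat u(v)$. Hence
\begin{equation}\label{eq:resample}
\text{if }(u,v)\sim\nu,\text{ then }(u,\hat v(u))\sim\nu\text{ and }(\hat u(v),v)\sim\nu.
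\end{equation}
For $x=(u,v)\in F$ define
\[
H(x)=\{i\in S_1:\pi^i(\hat v(u))\text{ is heavy}\}\cup\{i\in S_2:\pi^i(\hat u(v))\text{ is heavy}\},
\]
and give $x$ the label $\ell(x)=(\hat u(v),\hat v(u),x_{H(x)})$. The first two entries of the label determine $H(x)$. Let $F_\ell$ be the set of points with label $\ell$, and let $C_\ell=C(P_\ell,N_\ell)$ be the subcube that fixes the coordinates in $H(x)$ to their values in the label. In the next two claims, expectations are over both $x\sim\nu$ and the list.

\begin{claim}\label{claim:codim}
$\E[c(C_{\ell(x)})]\leq k+17M$. If $f$ is monotone or $p\leq1/4$, then also $\E\big[\frac p{1-p}|N_{\ell(x)}|\big]\leq16M$.
\end{claim}
\begin{proof}
By~\eqref{eq:resample}, coordinate $i$ contributes $\E[\omega(x_i)1_{\pi\text{ heavy}}]$ to the first expectation, where $\pi=\pi^i(x_{S'(i)})$. Given $x_{S'(i)}$, the mean of $\omega(x_i)$ is $\beta(\pi)+2p\pi_0$. By Claim~\ref{claim:onedim} the contribution is at most $\E\beta(\pi)+8\delta_i(S'(i))$. Now sum over $i$, using~\eqref{eq:beta} and Claim~\ref{claim:split}.

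The contribution of $i$ to the second expectation is $\E\big[(\frac p{1-p}\pi_-+p\pi_0)1_{\pi\text{ heavy}}\big]$. If $f$ is monotone then $\pi_-=0$. So in either case Claim~\ref{claim:onedim} bounds the contribution by $8\delta_i(S'(i))$.
\end{proof}

\begin{claim}\label{claim:inner}
$\E[b_{\ell(x)}]\leq36M$.
\end{claim}
\begin{proof}
By definition, $\E[b_{\ell(x)}]$ is the sum over $i$ of $\E[\omega(x_i)1_{\mathcal E_i}]$, where $\mathcal E_i$ is the event that $i\notin H(x)$ and $x\oplus e_i\notin F_{\ell(x)}$. By symmetry we may take $i\in S_1$. Put $u'=u\oplus e_i$. We first show that $\mathcal E_i$ implies one of the following events:
\begin{enumerate}
\item[(a)] $\pi^i(\hat v(u))$ is light and $\hat v(u)\notin V(u')$;
\item[(b)] $v\notin V(u')$ and $\hat v(u)\in V(u')$;
\item[(c)] $v\in V(u')$ and $\hat v(u')\notin V(u)$.
\end{enumerate}
Suppose $i\notin H(x)$ and none of them holds. Then $\hat v(u)\in V(u')$ by (a), hence $v\in V(u')$ by (b), and hence $\hat v(u')\in V(u)$ by (c). So $\hat v(u)$ and $\hat v(u')$ both equal the first $v^j$ in $V(u)\cap V(u')$. The point $(u',v)$ is therefore in $F$, has the same first two label entries as $x$, and agrees with $x$ on $H(x)$. Thus it has the same label, and $\mathcal E_i$ fails.

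By~\eqref{eq:resample}, the expectation of $\omega(x_i)1_{\mathrm{(a)}}$ is $\E[\beta(\pi)1_{\pi\text{ light}}]$ with $\pi=\pi^i(x_{S_2})$. This is at most $2\delta_i(S'(i))$ by Claim~\ref{claim:onedim}.

For (b) and (c), condition on $x_{S_1\setminus\{i\}}$, and now let $\pi=\pi^i(x_{S_1\setminus\{i\}})$. Let $V_0$ and $V_1$ be the sections $V(u)$ for $u_i=0$ and $u_i=1$, and put
\[
\alpha_+=\mu_p(V_1\setminus V_0),\qquad\alpha_-=\mu_p(V_0\setminus V_1),\qquad\alpha_0=\mu_p(V_0\cap V_1).
\]
With $Z=p\alpha_++(1-p)\alpha_-+\alpha_0$, we have $\pi=(p\alpha_+,(1-p)\alpha_-,\alpha_0)/Z$ and $\beta(\pi)=p(\alpha_++\alpha_-)/Z$. Separating $x_i=1$ from $x_i=0$, the conditional expectations of $\omega(x_i)1_{\mathrm{(b)}}$ and $\omega(x_i)1_{\mathrm{(c)}}$ are, respectively,
\[
\frac{p\alpha_+}Z\cdot\frac{\alpha_0}{\alpha_0+\alpha_+}+\frac{p\alpha_-}Z\cdot\frac{\alpha_0}{\alpha_0+\alpha_-}
\qquad\text{and}\qquad
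\frac{p\alpha_0}Z\cdot\frac{\alpha_-}{\alpha_0+\alpha_-}+\frac{p\alpha_0}Z\cdot\frac{\alpha_+}{\alpha_0+\alpha_+},
\]
where $0/0=0$. Each of the four terms is at most $\min(\beta(\pi),p\pi_0)$, which is at most $4\Delta(\pi)$ by Claim~\ref{claim:onedim}. So (b) and (c) together contribute at most $16\delta_i(S(i)\setminus\{i\})$. By Claim~\ref{claim:split}, the total over all $i$ is at most $2\cdot2M+16\cdot2M$.
\end{proof}

By~\eqref{eq:rbc}, the two claims give $\E[r_{\ell(x)}-k]\leq53M$. If $f$ is monotone or $p\leq1/4$, we replace $C_\ell$ by $C(P_\ell,\emptyset)$. This leaves $r_\ell$ unchanged and increases $b_\ell$ by $\frac p{1-p}|N_\ell|$. In all cases $\E[b_{\ell(x)}]\leq52M$. Fixing a list for which the sum of the two quantities is at most its mean proves Lemma~\ref{lem:partition}.

\subsection{The Third Step: Approximating the Pieces}
We identify a set $A$ with the positive subcube $C(A,\emptyset)$. For a family $\cA$ of sets, write $\cA(x)=\{A\in\cA:A\subseteq x\}$. The next lemma is extracted from~\cite[Section 3]{FM}.

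\begin{lemma}\label{lem:FM}
For every Boolean function $\phi$ and integer $d\geq1$, there are a family $\cA$ of sets of size at most $d$ and a function $\psi$ determined by $\cA$ such that
\[
\Pr[\phi\neq\psi]\leq\frac{60B[\phi]}d\qquad\text{and}\qquad\sum_{A\in\cA}p^{|A|}\leq2^{O(d)}\mu_p(\phi).
\]
\end{lemma}
\begin{proof}
Let $\phi_d$ be the part of $\phi$ of degree at most $d$. By~\eqref{eq:degree}, $\|\phi-\phi_d\|_2^2\leq B[\phi]/d$. Put $\eta=(d5^d)^{-4}$ and $\cH=\{T\neq\emptyset:\|\partial_T\phi_d\|_2^2\geq\eta\}$. Members of $\cH$ have size at most $d$. Let $\cS$ consist of the sets of size at most $d$ that are unions of members of $\cH$, including $\emptyset$, and let $h=\sum_{S\in\cS}\widehat\phi(S)\chi_S$.

Every $S\notin\cS$ of size at most $d$ has an element $i$ such that no $T\in\cH$ satisfies $i\in T\subseteq S$. Put $S$ in a class $\mathcal B_i$ for one such $i$, and let $\xi_i=\sigma^{-1}\sum_{S\in\mathcal B_i}\widehat\phi(S)\chi_{S\setminus\{i\}}$. If $i\in T$ or $T\cup\{i\}\in\cH$, then $\partial_T\xi_i=0$. Otherwise $\|\partial_T\xi_i\|_2^2\leq\|\partial_{T\cup\{i\}}\phi_d\|_2^2<\eta$. Also $\|\xi_i\|_2\leq\|\partial_i\phi\|_2$, and $\partial_i\phi$ takes values in $\{-1,0,1\}$. By H\"older's inequality, Lemma~\ref{lem:GH} and~\eqref{eq:degree},
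\[
\|\phi_d-h\|_2^2=\sigma^2\sum_i\langle\xi_i,\partial_i\phi\rangle\leq\sigma^2\sum_i\|\xi_i\|_4\|\partial_i\phi\|_{4/3}\leq5^d\eta^{1/4}\sigma^2\sum_i\Pr[\partial_i\phi\neq0]\leq\frac{B[\phi]}d.
\]

Next, for a point $y$ let $h_y(x)=\sum_{S\in\cS}\widehat\phi(S)\sigma^{-|S|}\prod_{i\in S}(x_i-y_i)$. For independent $p$-biased $x$ and $y$, the variables $(x_i-y_i)/\sigma$ are independent, with mean $0$ and variance $2$. So $\E_y\|h_y\|_2^2=\sum_{S\in\cS}2^{|S|}\widehat\phi(S)^2$, and clearly $\E_yh_y=h$. Let $m=d2^d$, sample $y^1,\ldots,y^m\sim\mu_p$ independently, and let $\bar h$ be the average of the $h_{y^j}$. Then
\[
\E\|\bar h-h\|_2^2=\frac1m\sum_{S\in\cS}(2^{|S|}-1)\widehat\phi(S)^2\leq\frac{B[\phi]}d.
\]
Let $\cA_0$ consist of all $A$ with $T\setminus y^j\subseteq A\subseteq T$ for some $T\in\cH$ and $j\in[m]$. For fixed $T$ and $j$, the expected sum of $p^{|A|}$ over these sets is $((1-p)p+p(1+p))^{|T|}=(2p)^{|T|}$. Since $2p/\sigma^2\leq4$,
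\[
\E\sum_{A\in\cA_0}p^{|A|}\leq\frac m\eta\sum_T(2p)^{|T|}\|\partial_T\phi_d\|_2^2\leq\frac m\eta\sum_{|S|\leq d}5^{|S|}\widehat\phi(S)^2\leq2^{O(d)}\mu_p(\phi).
\]
By Markov's inequality we can fix the $y^j$ so that both random quantities are at most three times these bounds. Then $\|\phi-\bar h\|_2^2\leq15B[\phi]/d$, and $\psi=1_{\bar h\geq1/2}$ has the required error.

Finally, $\prod_{i\in S}(x_i-y_i)$ equals $(-1)^{|S\cap y|}$ if $x\cap S=S\setminus y$, and is $0$ otherwise. For $S\in\cS$, this condition is a conjunction of conditions $x\cap T=T\setminus y$ with $T\in\cH$. For $y=y^j$, each of these can be read off from $\cA_0(x)$. So $\bar h(x)$ depends only on $\cA_0(x)$, and it equals $\widehat\phi(\emptyset)=\mu_p(\phi)$ when $\cA_0(x)$ is empty. Take $\cA=\cA_0$ if $\mu_p(\phi)<1/2$, and $\cA=\cA_0\cup\{\emptyset\}$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cubes}]
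Take the partition of Lemma~\ref{lem:partition}, and call $\ell$ \emph{good} if $b_\ell+(r_\ell-k)\leq d$. By Markov's inequality and Fact~\ref{fact:han},
\begin{equation}\label{eq:good}
\Pr_{x\sim\nu}[\ell(x)\text{ is not good}]\leq\frac{105M}d,\qquad\text{and}\qquad\mu_p(F_\ell)\geq p^{r_\ell}\geq p^d\mu\ \text{ for good }\ell.
\end{equation}
For good $\ell$, view the indicator of $F_\ell$ as a function $\phi_\ell$ of the free coordinates of $C_\ell$. Then $\mu_p(C_\ell)\mu_p(\phi_\ell)=\mu_p(F_\ell)$ and $B[\phi_\ell]=b_\ell\,\mu_p(\phi_\ell)$. Let $\cA_\ell$ and $\psi_\ell$ be given by Lemma~\ref{lem:FM}, and set
\[
g=\bigvee_{\ell\text{ good}}(1_{C_\ell}\wedge\psi_\ell),\qquad\cC=\{C(P_\ell\cup A,N_\ell):\ell\text{ good},\ A\in\cA_\ell\}.
\]
If no subcube coming from $\ell$ contains $x$, then the $\ell$-th term of $g$ vanishes at $x$. Otherwise $x\in C_\ell$, and the subcubes containing $x$ reveal $\cA_\ell(x)$. So $g$ is determined by $\cC$. Its error satisfies
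\[
\Pr[f\neq g]\leq\frac{105M\mu}d+\sum_{\ell\text{ good}}\mu_p(C_\ell)\frac{60B[\phi_\ell]}d\leq\frac{105M\mu}d+\frac{60}d\sum_\ell\mu_p(F_\ell)b_\ell=O\Big(\frac{M\mu}d\Big).
\]
The measures of the subcubes sum to at most $2^{O(d)}\sum_\ell\mu_p(C_\ell)\mu_p(\phi_\ell)\leq2^{O(d)}\mu$. Each of them is at least $p^d\mu_p(C_\ell)\geq p^{2d}\mu$, by~\eqref{eq:good}. The subcubes are positive whenever the $C_\ell$ are.
\end{proof}

\subsection{The Fourth Step: Building the Decision List}\label{sec:list}
From now on $\eps$ and $M$ are as in Theorem~\ref{thm:main}. Let $d=\lceil C_0M/\eps\rceil$ for a large absolute constant $C_0$, and let $g$ and $\cC$ be as constructed above. Since $M/\eps\geq\log_2(1/\eps)\geq1$, we may assume that
\begin{equation}\label{eq:d}
\Pr[f\neq g]\leq\frac{\eps\mu}8,\qquad\frac{315M}d\leq\frac\eps4,\qquad2^{-d}\leq\frac\eps8.
\end{equation}
Fix an integer $t$ with $2d\leq t=O(d)$ such that $\sum_{C\in\cC}\mu_p(C)\leq2^t\mu$ and $|\cC|\leq p^{-t}$. When the subcubes are positive, we denote the corresponding family of sets by $\cA$, and we let $J(x)$ be the union of the members of $\cA(x)$. In that case $p^{2d}\mu\leq p^{|A|}\leq2^t\mu$, so
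\begin{equation}\label{eq:sizes}
k-t\leq|A|\leq k+t\qquad\text{for all }A\in\cA.
\end{equation}

Suppose $g$ is a function of monotone Boolean functions $G_1,\ldots,G_m$. Call $S\subseteq x$ a \emph{witness} for $x$ if $G_j(S)=G_j(x)$ for all $j$.

\begin{claim}\label{claim:witness}
For every $w\geq0$, some positive decision list of width at most $w$ agrees with $g$ on all inputs that have a witness of size at most $w$.
\end{claim}
\begin{proof}
List the rules $(S,g(S))$ for all $|S|\leq w$, in non-increasing order of $\sum_jG_j(S)$. Let $x$ have a witness of size at most $w$, and let $S$ be the first listed subset of $x$. Then $\sum_jG_j(S)\geq\sum_jG_j(x)$. By monotonicity $G_j(S)=G_j(x)$ for every $j$, so $g(S)=g(x)$.
\end{proof}

\begin{claim}\label{claim:short}
The functions $G_j$ can be chosen so that, with probability at least $1-2^{1-t}\mu$, a point $x\sim\mu_p$ has a witness of size at most $k+2^{O(t)}$.
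\end{claim}
\begin{proof}
First let $p\leq1/4$. Use the functions $\AND_A$ for $A\in\cA$, so that $J(x)$ is a witness for $x$. By Markov's inequality, $\Pr[|\cA(x)|>4^t]\leq2^{-t}\mu$. By a union bound, the probability that some $A,A'\in\cA(x)$ have $|A\cup A'|>k+3t$ is at most $p^{-2t}p^{k+3t}\leq2^{-t}\mu$. Outside these events,~\eqref{eq:sizes} gives $|A'\setminus A|\leq4t$ for all $A,A'\in\cA(x)$. Hence $|J(x)|\leq k+t+4t\cdot4^t$.

Now let $p>1/4$, so that $|\cC|\leq4^t$. For each $C(P,N)\in\cC$ use the two functions $\AND_P$ and $\AND_P\wedge\OR_N$, which together determine membership in $C(P,N)$. Let $Q(x)$ be the union of those sets $P$ that are contained in $x$. Adding at most one element of $x\cap N$ for each subcube turns $Q(x)$ into a witness. The set $Q(x)$ is contained in $x$ and takes at most $2^{|\cC|}$ values. Therefore
\[
\Pr\big[|Q(x)|>k+|\cC|+t\big]\leq2^{|\cC|}p^{k+|\cC|+t}\leq2^{-t}\mu.
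\]
Outside this event the witness has size at most $k+2\cdot4^t+t$.
\end{proof}

\subsection{Concluding the Proof}
Claims~\ref{claim:witness} and~\ref{claim:short} give a positive decision list of width $k+2^{O(t)}=\log_p\mu+2^{O(M/\eps)}$. By~\eqref{eq:d}, it differs from $f$ with probability at most $\eps\mu/8+2^{1-t}\mu\leq\eps\mu$. This proves Theorem~\ref{thm:main}.\qed

\section{The Monotone Case}
We now prove Theorem~\ref{thm:mono}. Let $f$ be monotone, and keep the notation of Section~\ref{sec:list}. All subcubes are positive. By~\eqref{eq:rbc} and~\eqref{eq:good}, there are at most $p^{-d}$ good pieces, and
\begin{equation}\label{eq:kernel}
k-d\leq|P_\ell|\leq k+d\qquad\text{for good }\ell.
\end{equation}

\subsection{High-level Overview}
We turn $g$ into a monotone function $g^y$ using an auxiliary point $y\sim\mu_p$. The value $g^y(x)$ is decided by the part of $x$ that lies in $J(x\cup y)$, so we need $\cA(x\cup y)$ to be small. The union has bias
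\[
p'=p(2-p).
\]
In~\cite{LM,FM} the sets in $\cA$ are short, and passing from $p$ to $p'$ costs little. Our sets have size about $k$, so the cost is about $(2-p)^k$. However, only inputs $x\in F$ matter. For a typical such $x$, we show that a random thinning of $x\cup y$ back to bias $p$ lands in $F$ with probability at most about $(2-p)^{-k}$. The two factors cancel.

\subsection{The Monotonization Procedure}
Given $y\subseteq[n]$, define operators on Boolean functions by
\[
(O_i\phi)(x)=\begin{cases}\phi(x)\vee\phi(x\setminus\{i\})&\text{if }i\notin y,\\ \phi(x)\wedge\phi(x\cup\{i\})&\text{if }i\in y,\end{cases}
\]
and let $g^y=O_n\cdots O_1g$. These are the random shifts of Liu and Meng~\cite{LM}, and the next lemma restates their analysis.

\begin{lemma}\label{lem:shift}
The function $g^y$ is monotone for every $y$, and $\E_{y\sim\mu_p}\Pr[g^y\neq f]\leq\Pr[g\neq f]$. Moreover, $g^y(S)=g^y(x)$ whenever $x\cap J(x\cup y)\subseteq S\subseteq x$.
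\end{lemma}
\begin{proof}
The operator $O_i$ creates monotonicity in direction $i$ and preserves it in the other directions. It changes only the edges in direction $i$ whose lower and upper values are $(1,0)$. These become $(1,1)$ with probability $1-p$ and $(0,0)$ with probability $p$. If $f$ has values $(0,0)$ on such an edge, the expected error conditioned on the edge is $1-p$ both before and after. If it has values $(1,1)$, the error is $p$ both before and after. If it has values $(0,1)$, the error was already $1$. Applying this for $i=1,\ldots,n$ gives the error bound.

For the last statement let $z=x\cup y$. For $x'\subseteq z$, the value $g(x')$ depends only on $x'\cap J(z)$. Deleting an element, or adding an element of $y$, keeps a set inside $z$ and preserves agreement on $J(z)$. So each $O_i$ preserves this property, and $g^y$ has it too.
\end{proof}

\subsection{Adding a Random Set}
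Put $L'=\ln(1/p')$ and $\lambda=p/p'\in(1/2,2/3]$. We begin with a one-bit data processing inequality.

\begin{fact}\label{fact:sdpi}
For $s\in[0,1]$, put $q=p+(1-p)s$ and $q'=p'+(1-p')s$. Then $\KL(q'\|p')/L'\leq\KL(q\|p)/L$.
\end{fact}
\begin{proof}
Let $\gamma(s)$ be the right side minus the left side. It is continuous on $[0,1]$, and $\gamma(0)=\gamma'(0)=\gamma(1)=0$. For $0<s<1$,
\[
\gamma''(s)=\frac{(1-p)L'q'-(1-p')Lq}{(1-s)LL'qq'}.
\]
The numerator is affine in $s$. It is negative at $s=1$, because $\ln(1/p)/(1-p)$ is strictly decreasing in $p$. So there is $s_0\in[0,1)$ such that $\gamma$ is convex on $[0,s_0]$ and concave on $[s_0,1]$. Convexity gives $\gamma\geq0$ on the first interval, and concavity then gives it on the second.
\end{proof}

For the rest of this subsection, $x\sim\nu$ and $y\sim\mu_p$ are independent, $z=x\cup y$, and $\ell=\ell(x)$. Let $\mu_\lambda^z$ be the $\lambda$-biased measure on the subsets of $z$. The pair $(x,z)$ has probability
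\begin{equation}\label{eq:joint}
\mu_{p'}(z)\,\mu_\lambda^z(x)\,f(x)/\mu,
\end{equation}
as one checks coordinate by coordinate. In particular, $z$ has density $\mu_\lambda^z(F)/\mu$ with respect to $\mu_{p'}$. The following claim bounds the conditional entropy of $\ell$ given $z$.

\begin{claim}\label{claim:entropy}
$\displaystyle\E\ln\frac{\mu_\lambda^z(F)}{\mu_\lambda^z(F_\ell)}\leq210M$.
\end{claim}
\begin{proof}
Since $f$ is monotone, $\Pr[x_i=1\mid x_{<i}]=p+(1-p)s_i$ for some $s_i=s_i(x_{<i})\in[0,1]$. Hence $\Pr[z_i=1\mid x_{<i},y_{<i}]=p'+(1-p')s_i$. By the chain rule, convexity and Fact~\ref{fact:sdpi},
\[
\E\ln\frac{\mu_\lambda^z(F)}\mu=\sum_i\E\KL(\Pr[z_i=1\mid z_{<i}]\,\|\,p')\leq\sum_i\E\KL(p'+(1-p')s_i\,\|\,p')\leq\frac{L'}L\KL(\nu\|\mu_p)=kL'.
\]
As $\ln\mu=-kL$ and $L-L'=\ln(1/\lambda)$, this says that
\begin{equation}\label{eq:upper}
\E\ln\mu_\lambda^z(F)\leq-k\ln(1/\lambda).
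\end{equation}

By~\eqref{eq:joint}, given $z$ and $\ell$ the point $x$ has distribution $\mu_\lambda^z(\cdot\mid F_\ell)$. We apply Fact~\ref{fact:han} in the cube of subsets of $z$, and average. There $s_+$ counts the $i\in x$ with $x\oplus e_i\notin F_\ell$, so $\E s_+\leq\E r_\ell$. Similarly $s_-$ counts the $i\in y\setminus x$ with $x\oplus e_i\notin F_\ell$. Every $i\notin x$ is a free coordinate of $C_\ell$, and given $x$ it lies in $y$ with probability $p\leq\omega(0)$. So $\E s_-\leq\E b_\ell$. Since $1-\lambda\geq1/3$, we get
\[
\E\ln\frac1{\mu_\lambda^z(F_\ell)}\leq\E[r_\ell]\ln\frac1\lambda+\E[b_\ell]\ln3.
\]
Adding~\eqref{eq:upper} bounds the expectation in the claim by $\E[r_\ell-k]\ln2+\E[b_\ell]\ln3$. Now use Lemma~\ref{lem:partition}.
\end{proof}

\begin{claim}\label{claim:sparse}
Let $R=64^t$. With probability at least $1-\eps/2$, the index $\ell$ is good, $|\cA(z)|\leq R$, and $|A\setminus P_\ell|\leq12t$ for all $A\in\cA(z)$.
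\end{claim}
\begin{proof}
The logarithm in Claim~\ref{claim:entropy} is non-negative. By Markov's inequality and~\eqref{eq:good}, with probability at least $1-315M/d$ it is at most $d$ and $\ell$ is good. In that case,~\eqref{eq:kernel} gives
\[
\mu_\lambda^z(F)\leq e^d\mu_\lambda^z(F_\ell)\leq e^d\lambda^{|P_\ell|}\leq8^d\lambda^k.
\]
By~\eqref{eq:sizes}, $(p')^{|A|}\leq2^t\lambda^{-k}p^{|A|}$ for all $A\in\cA$. Using the density of $z$, and Markov's inequality under $\mu_{p'}$, we obtain
\[
\Pr\big[\mu_\lambda^z(F)\leq8^d\lambda^k\text{ and }|\cA(z)|>R\big]\leq\frac{8^d\lambda^k}\mu\cdot\frac1R\sum_{A\in\cA}(p')^{|A|}\leq\frac{8^d4^t}R\leq2^{-t}.
\]

Next, $p'\leq p^{1/3}$, since $(2-p)p^{2/3}$ increases on $(0,1/2]$ and is less than $1$ at $p=1/2$. Fix a good index $j$ and a set $A\in\cA$ with $|A\setminus P_j|>12t$. Then
\[
\Pr[\ell=j\text{ and }A\subseteq z]\leq\frac{p^{|P_j|}(p')^{|A\setminus P_j|}}\mu\leq p^{4t-d}.
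\]
There are at most $p^{-d-t}$ such pairs, so their total probability is at most $p^{3t-2d}\leq2^{-t}$. Altogether the failure probability is at most $315M/d+2^{1-t}$, which is at most $\eps/2$ by~\eqref{eq:d}.
\end{proof}

\subsection{The Monotone Approximation}
Let $\cT$ be the family of all sets $S$ that satisfy
\[
P_\ell\subseteq S\subseteq P_\ell\cup A_1\cup\dots\cup A_j
\]
for some good $\ell$, some $0\leq j\leq R$, and some $A_1,\ldots,A_j\in\cA$ with $|A_i\setminus P_\ell|\leq12t$. Each member of $\cT$ has size at most $k+d+12tR=k+2^{O(d)}$, and
\[
|\cT|\leq p^{-d}(p^{-t}+1)^R\,2^{12tR}\leq(1/p)^{2^{O(d)}}.
\]
Define the monotone DNF
\[
D^y=\bigvee_{S\in\cT:\ g^y(S)=1}\AND_S.
\]
Since $g^y$ is monotone, $D^y\leq g^y$. So $D^y(x)=f(x)$ whenever $g^y(x)=f(x)=0$. Now suppose that $g^y(x)=f(x)=1$ and that $(x,y)$ satisfies the conclusion of Claim~\ref{claim:sparse}. Then $S=P_{\ell(x)}\cup(x\cap J(x\cup y))$ is a subset of $x$ and belongs to $\cT$. By Lemma~\ref{lem:shift} we have $g^y(S)=1$, and so $D^y(x)=1$. It follows that
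\[
\E_y\Pr[D^y\neq f]\leq\E_y\Pr[g^y\neq f]+\frac{\eps\mu}2\leq\frac{\eps\mu}8+\frac{\eps\mu}2.
\]
Some $y$ therefore has error at most $\eps\mu$, which proves Theorem~\ref{thm:mono}.\qed

\section{Conclusion}
\subsection{Tightness Examples}\label{sec:tight}
The intersection of a subcube with a dual tribes function shows that both terms in the width bound are needed, for every bias.

\begin{claim}
There is an absolute constant $C_1$ such that the following holds. Let $0<p\leq1/2$, $0<\eps\leq1/16$ and $M\geq C_1\eps\log_2(1/\eps)$, and let $j\geq0$ be an integer. Then there is a monotone $f$ with $j\leq\log_p\mu\leq j+1$ and $\Exc[f]\leq M$, such that every positive decision list that is $\eps\mu$-close to $f$ has width at least $\log_p\mu+2^{\Omega(M/\eps)}$.
\end{claim}
\begin{proof}
Let $\theta=e^{-M/(20\eps)}$, and let $m$ be the largest integer with $\zeta:=(1-p)^m\geq\theta$. For large $C_1$ we have $\zeta\leq2\theta\leq\eps^2$. Put $s=\lceil4\eps/\zeta\rceil$, so that $4\eps\leq s\zeta\leq5\eps$. Take disjoint sets $P,Y_1,\ldots,Y_s$ with $|P|=j$ and $|Y_a|=m$, and let
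\[
f=\AND_P\wedge\OR_{Y_1}\wedge\dots\wedge\OR_{Y_s}.
\]
Then $\mu=p^j(1-\zeta)^s$ and $(1-\zeta)^s\geq1/2$, so $j\leq\log_p\mu\leq j+1$. Since $mp\leq\ln(1/\zeta)\leq M/(20\eps)$,
\[
\frac{B[f]}\mu=j+\frac{smp\,\zeta}{(1-p)(1-\zeta)}\leq j+4s\zeta\cdot\frac M{20\eps}\leq j+M.
\]

Suppose that a positive decision list $D$ of width at most $j+s/2$ is $\eps\mu$-close to $f$. The set $G=\{x:f(x)=D(x)=1\}$ has measure at least $(1-\eps)\mu$. For $x\in G$, let $S_x$ be the set in the first rule that $x$ satisfies, or $\emptyset$ if there is none. Then $D(x')=1$ whenever $S_x\subseteq x'\subseteq x$. Let $G_1$ be the set of $x\in G$ with $P\not\subseteq S_x$, and let $G_2=G\setminus G_1$.

For $x\in G_1$, deleting one element of $P\setminus S_x$ gives a point where $D$ errs. This map is injective and does not decrease the measure of a point. So the errors that do not contain $P$ have measure at least $\mu_p(G_1)$.

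For $x\in G_2$, the set $S_x$ avoids at least $s/2$ of the blocks, and emptying any one of these blocks gives an error $x'\supseteq P$. The point $x'$ determines the emptied block, and the points $x$ leading to it have total measure at most $\mu_p(x')/\zeta$. So the errors that contain $P$ have measure at least $(s\zeta/2)\mu_p(G_2)\geq2\eps\mu_p(G_2)$.

The total error is thus at least $2\eps(1-\eps)\mu>\eps\mu$, a contradiction. Finally, $s/2\geq2\eps/\zeta\geq2\zeta^{-1/2}$, so $j+s/2\geq\log_p\mu+\zeta^{-1/2}=\log_p\mu+2^{\Omega(M/\eps)}$.
\end{proof}

\end{document}
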